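\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\defeq}{\coloneqq}
\newcommand{\E}{\mathbb{E}}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\chiDP}{\chi_{\mathrm{DP}}}

\title{Reed's bound for colorings and correspondence colorings of $K_r$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Reed conjectured in 1998 that every graph of maximum degree $\Delta$ and clique number $\omega$ has chromatic number at most $\lceil(\Delta+1+\omega)/2\rceil$. We prove this bound up to an additive error of $O(\sqrt{\Delta}\log\Delta)$. This determines, to within the same error, the largest chromatic number of a $K_r$-free graph of maximum degree $\Delta$ whenever $\sqrt{\Delta\log\Delta}\ll r\le\Delta$.

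We also show that Reed's bound holds asymptotically for correspondence coloring: every such graph has correspondence chromatic number at most $(\Delta+\omega)/2+o(\Delta)$. In this setting no colors can be kept in reserve, and the last uncolored vertex has to be colored by a recoloring of unbounded length. We find it by combining a structure theorem for digraphs of large out-degree with random sparsification and the regularity lemma.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The greedy algorithm colors every graph of maximum degree $\Delta$ with $\Delta+1$ colors. In 1968, Vizing \cite{Vizing} asked how many colors can be saved when the graph is $K_r$-free.

For fixed $r$, the order of magnitude is now known. Alon, Krivelevich, and Sudakov \cite{AKS} conjectured that $O_r(\Delta/\log\Delta)$ colors suffice, strengthening a conjecture of Ajtai, Erd\H{o}s, Koml\'os, and Szemer\'edi \cite{AEKS} on independent sets. Dhawan, Janzer, and Methuku \cite{DJM} proved the corresponding bounds for $K_{t,t,t}$-free graphs, and both conjectures were then settled in preprints of OpenAI \cite{OAI1,OAI2}.

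The paper \cite{DJM} points to two further directions: forbidden graphs whose size grows with $\Delta$, and list and correspondence coloring. We pursue both. When the forbidden clique may be large, the central problem is the following.

\begin{conjecture}[Reed \cite{Reed}]\label{conj: Reed}
Every graph $G$ of maximum degree $\Delta$ and clique number $\omega$ satisfies
\[\chi(G)\le\left\lceil\frac{\Delta+1+\omega}{2}\right\rceil.\]
\end{conjecture}

The same bound has been conjectured for the list chromatic number $\chi_\ell$; see \cite{KP}. Reed verified his conjecture when the clique number is very close to the maximum degree.

\begin{theorem}[Reed \cite{Reed}]\label{theorem: Reed}
Conjecture~\ref{conj: Reed} holds if $\Delta$ is sufficiently large and $\omega\ge(1-10^{-8})\Delta$.
\end{theorem}

Much of the subsequent work on general graphs concerns the largest $\eps$ for which
\begin{equation}\label{eq: eps}
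\chi(G)\le\lceil(1-\eps)(\Delta+1)+\eps\omega\rceil
\end{equation}
holds for large $\Delta$. The conjecture predicts $\eps=1/2$. Table~\ref{table} lists the published bounds.

\begin{table}[htb]
\caption{Values of $\eps$ for which \eqref{eq: eps} holds for large $\Delta$.}\label{table}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l||l|}
\hline
$\eps$ & References\\\hline\hline
some $\eps>0$ & Reed \cite{Reed}\\\hline
$1/26$ & Bonamy--Perrett--Postle \cite{BPP}\\\hline
$1/13$ (also for $\chi_\ell$) & Delcourt--Postle \cite{DeP}\\\hline
$0.119$ & Hurley--de Joannis de Verclos--Kang \cite{HJK}\\\hline
\end{tabular}
\end{table}

\subsection{Main results}

Our first result proves Conjecture~\ref{conj: Reed} up to an error of roughly $\sqrt\Delta$.

\begin{theorem}\label{theorem: coloring}
Every graph $G$ of maximum degree $\Delta\ge2$ and clique number $\omega$ satisfies
\[\chi(G)\le\frac{\Delta+\omega}{2}+O\big(\sqrt\Delta\log\Delta\big).\]
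\end{theorem}

Using Theorem~\ref{theorem: Reed} when $\omega\ge(1-10^{-8})\Delta$ and Theorem~\ref{theorem: coloring} otherwise, we obtain \eqref{eq: eps} for every $\eps<1/2$ and all large $\Delta$. We do not prove Conjecture~\ref{conj: Reed} itself.

Our second result concerns correspondence coloring, introduced by Dvo\v{r}\'ak and Postle \cite{DP}. A \emph{correspondence cover} of $G$ is a pair $(L,H)$ in which $H$ is a graph and the \emph{lists} $L(v)$, $v\in V(G)$, partition $V(H)$ into independent sets. The edges between $L(u)$ and $L(v)$ must form a matching, which is empty unless $uv\in E(G)$. An \emph{$(L,H)$-coloring} is an independent set of $H$ that contains one element of each list. The least $k$ such that every cover with lists of size $k$ has a coloring is denoted by $\chiDP(G)$. We have $\chi\le\chi_\ell\le\chiDP$.

\begin{theorem}\label{theorem: DP}
For every $\eps>0$ there exists $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$. Let $G$ have maximum degree at most $\Delta$, and let $(L,H)$ be a correspondence cover of $G$ with
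\[|L(v)|\ge\frac{\deg_G(v)+\omega(H)}{2}+\eps\Delta\qquad\text{for all }v\in V(G).\]
Then $G$ has an $(L,H)$-coloring. In particular, since $\omega(H)\le\omega(G)$,
\[\chiDP(G)\le\frac{\Delta+\omega(G)}{2}+o(\Delta).\]
\end{theorem}

Both theorems are sharp up to their error terms. By Kim's theorem \cite{Kim}, there is an integer $w=O(\sqrt{\Delta\log\Delta})$ such that for every $n\le\Delta+1$ some $n$-vertex graph has independence number at most $2$ and clique number at most $w$. For $w\le\omega\le\Delta+1$, take such a graph with $n=\Delta+1-\omega+w$ and join it to $K_{\omega-w}$. The result has $\Delta+1$ vertices, clique number at most $\omega$, and chromatic number at least $(\Delta+1+\omega-w)/2$. This answers Vizing's question asymptotically for large cliques.

\begin{corollary}
There is a constant $C$ such that the following holds for $C\sqrt{\Delta\log\Delta}\le r\le\Delta$. Among $K_r$-free graphs of maximum degree at most $\Delta$, the largest chromatic number is $(\Delta+r)/2+O(\sqrt\Delta\log\Delta)$, and the largest list and correspondence chromatic numbers are $(\Delta+r)/2+o(\Delta)$.
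\end{corollary}

\subsection{Notation}

All graphs and digraphs are finite, with no loops or parallel edges; opposite arcs are allowed. Logarithms are natural. We write $N_G(v)$ for the neighborhood of $v$, and $e_H(X,Y)$ for the number of adjacent ordered pairs in $X\times Y$. In a digraph, $N^+(X)$ and $N^-(X)$ are the sets of out-neighbors and in-neighbors of vertices in $X$. Paths in digraphs are directed and may consist of one vertex. The vertices of a cover graph are called \emph{colors}, and $v$ is the \emph{owner} of each color in $L(v)$.

\subsection{Comparison with prior work}

\subsubsection*{Sparse neighborhoods}
The bounds in Table~\ref{table} color a graph randomly and gain from colors that are repeated in a neighborhood. The gain is governed by the number of non-edges in neighborhoods. This parameter cannot distinguish a clique from the complement of a perfect matching, although the latter needs half as many colors. Our arguments gain from individual non-edges.

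\subsubsection*{Maximum independent sets}
The fractional relaxation of Conjecture~\ref{conj: Reed} is proved in \cite[Ch.~21]{MR}. That proof rests on an observation that is also our starting point: if $x$ lies in a maximum independent set, then the vertices whose only neighbor in the set is $x$ form a clique. Passing an uncolored vertex along a sequence of such exchanges is a classical device, familiar from proofs of the theorems of Brooks and Vizing.

\subsubsection*{Correspondence coloring}
Strong bounds on $\chiDP$ are known when $\omega$ is small \cite{BKNP,OAI2} and when $\omega$ is within a constant of $\Delta$ \cite{DKM}. Our proof of Theorem~\ref{theorem: DP} borrows several ideas from other areas. Lemma~\ref{lemma: near cliques} adapts the regularity proof of the induced matching theorem of Ruzsa and Szemer\'edi \cite{RS}. Lemma~\ref{lemma: digraph} is modeled on Edmonds' blossoms \cite{Edmonds} and Lov\'asz's tight cut decomposition \cite{Lovasz}. Alon and Linial \cite{AL} used the Local Lemma to find a subdigraph all of whose cycles have a desired property, and we do the same. Finally, we encode large sets by small fingerprints, in the manner of Kleitman and Winston \cite{KW}.

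\subsection{Proof overview}

Take a partial $k$-coloring with as many colored vertices as possible, and call the uncolored vertices \emph{holes}. A hole sees every color, so it sees at least $2k-\Delta$ colors exactly once. It may take any of these, and the neighbor that had the color becomes a hole. If $k$ exceeds $(\Delta+\omega)/2$, then a hole has more than $\omega$ ways to leave a vertex. On the other hand, holes have essentially at most $\omega$ ways to enter a vertex $x$, because two nonadjacent holes could take the color of $x$ together.

\subsubsection*{The proof of Theorem~\ref{theorem: coloring}}
It follows that holes spread out when they move at random. Once every vertex has few holes among its neighbors, we color the holes greedily with new colors. The main difficulty is that two vertices of the same color may each be reachable by a hole, but never simultaneously. We show that a set of such mutually exclusive vertices obeys the same bound as a single vertex.

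\subsubsection*{The proof of Theorem~\ref{theorem: DP}}
For correspondence coloring there are no new colors, so we must eliminate a single hole. We look for nonadjacent ways to enter $x$ from two vertices $u,u'$, together with disjoint paths from the hole to $u$ and from $x$ to $u'$. These paths may be arbitrarily long. We therefore run them through a sparse random vertex set, chosen so that their steps cannot interfere. Lemma~\ref{lemma: digraph} provides a part of this set that is nearly closed, so that the count above applies, and that is connected well enough to contain the paths.

Mutual exclusion is no longer confined to color classes, and needs a different treatment. Lemma~\ref{lemma: near cliques} shows that it suffices to use non-edges from one fixed sparse graph. We then choose the coloring to minimize the number of pairs that could obstruct these non-edges.

\subsection{Structure of the paper}
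In \S\ref{section: prelim} we state the standard tools, and in \S\ref{section: structure} we prove the two structural lemmas. Theorem~\ref{theorem: coloring} is proved in \S\ref{section: coloring}, which does not depend on \S\ref{section: structure}. In \S\ref{section: DP} we prove Theorem~\ref{theorem: DP} assuming Proposition~\ref{prop: sample}, whose proof is in \S\ref{section: sample}. We close with open problems in \S\ref{section: remarks}.

\section{Preliminaries}\label{section: prelim}

We use the following form of the Lov\'asz Local Lemma.

\begin{lemma}\label{lemma: LLL}
Consider finitely many events, each event $E$ being determined by a nonempty set $\mathrm{vbl}(E)$ from a family of independent variables. Let $0<\lambda\le1$, and call $x_E\defeq\Pr[E]\,e^{\lambda|\mathrm{vbl}(E)|}$ the \emph{cost} of $E$. If, for each variable, the events involving it have total cost at most $\lambda/2$, then with positive probability no event occurs.
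\end{lemma}

\begin{proof}
All costs are at most $1/2$, so $1-x_{E'}\ge e^{-2x_{E'}}$. Hence the product of $1-x_{E'}$ over the events $E'$ sharing a variable with $E$ is at least $e^{-\lambda|\mathrm{vbl}(E)|}$. Thus $\Pr[E]\le x_E\prod(1-x_{E'})$, which is the hypothesis of the general Local Lemma \cite[Lemma~5.1.1]{AS}.
\end{proof}

\begin{theorem}[Chernoff bounds; see \cite{JLR}]
Let $X$ be a binomial random variable with mean $\mu$. Then $\Pr[X\le\mu/2]\le e^{-\mu/8}$. If $\mu\le m$ and $0<\gamma\le1$, then $\Pr[|X-\mu|\ge\gamma m]\le2e^{-\gamma^2m/3}$.
\end{theorem}

A pair $(X,Y)$ of disjoint vertex sets is \emph{$\rho$-regular} if, for all $X'\subseteq X$ and $Y'\subseteq Y$ with $|X'|\ge\rho|X|$ and $|Y'|\ge\rho|Y|$, the edge densities of $(X',Y')$ and $(X,Y)$ differ by at most $\rho$.

\begin{theorem}[Regularity Lemma \cite{Sz}]\label{theorem: regularity}
For every $\rho>0$ there exists $m_0$ such that the vertex set of every sufficiently large graph has a partition into $m$ parts, where $1/\rho\le m\le m_0$, whose sizes differ by at most one, and in which all but at most $\rho m^2$ pairs of parts are $\rho$-regular.
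\end{theorem}

We also use Menger's theorem, and the standard fact that in a graph of maximum degree at most $m$ each vertex lies in at most $(em)^z$ connected sets of size $z$.

\section{Structural results for near-cliques and digraphs}\label{section: structure}

The first lemma provides one sparse graph that contains a non-edge of every oversized near-clique.

\begin{lemma}\label{lemma: near cliques}
Let $\eps,\xi\in(0,1)$ and $K\ge1$, and let $\Delta$ be sufficiently large. For every graph $H$ of maximum degree at most $\Delta$ there is a graph $M$ on $V(H)$, of maximum degree at most $\xi\Delta$, with the following property. If $|Q|>\omega(H)+\eps\Delta$ and $Q\subseteq V(H)$ spans at most $K|Q|$ non-edges of $H$, then one of these non-edges is an edge of $M$.
\end{lemma}

\begin{proof}
Call $S\subseteq V(H)$ \emph{dense} if $|S|\ge\eps\Delta/2$ and each vertex of $S$ has at most $\sqrt\Delta$ non-neighbors in $S$. Dense sets have size at most $2\Delta$. Put $c\defeq\eps^2/100$ and $t\defeq\lceil5/\eps\rceil$. Let $\mathcal S$ be a maximal family of dense sets whose pairwise intersections have size at most $c\Delta$. No vertex $v$ lies in $t$ members of $\mathcal S$: their union would have size at least $t\eps\Delta/2-t^2c\Delta/2>2\Delta$, although all but $1+t\sqrt\Delta$ of its vertices are adjacent to $v$.

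The \emph{region} of $S\in\mathcal S$ is the set of vertices with at least $c\Delta/2$ neighbors in $S$. It contains $S$ and has size at most $4\Delta/c$. Each vertex lies in at most $2t/c$ regions. By maximality, every dense set shares more than $c\Delta$ vertices with some $S\in\mathcal S$, and so lies in the region of $S$.

Choose $\rho>0$ small in terms of $\eps$ and $\xi$. For each region $R$, apply Theorem~\ref{theorem: regularity} to the complement of $H[R]$. Call a non-edge of $H[R]$ \emph{rare} if it lies inside a part, in an irregular pair, or in a pair where the non-edges have density less than $2\rho$. There are at most $4\rho|R|^2$ rare non-edges. Call a vertex of $R$ \emph{exceptional} if it lies in more than $\xi c\Delta/(2t)$ of them. For small $\rho$ there are at most $\eps\Delta/4$ exceptional vertices, and $\rho|R|\le\eps\Delta/4$. For each region, put into $M$ its rare non-edges with no exceptional endpoint. Then $M$ has maximum degree at most $\xi\Delta$.

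Now let $Q$ be as in the statement. Then $|Q|\le\Delta+1+2K$, so by deleting $O(K\sqrt\Delta)$ vertices we obtain a dense set $Q'$ with $|Q'|>\omega(H)+\eps\Delta/2$. Take a region containing $Q'$. Discard its exceptional vertices and all parts $V_i$ with $|Q'\cap V_i|<\rho|V_i|$. More than $\omega(H)$ vertices of $Q'$ remain, so two of them are nonadjacent. If this non-edge is rare, it belongs to $M$. Otherwise it joins parts $V_i,V_j$ for which regularity gives at least $\rho^3|V_i||V_j|=\Omega(\Delta^2)$ non-edges inside $Q'$, a contradiction.
\end{proof}

The second lemma finds a nearly closed, well connected set in a digraph whose in-degrees are not much larger than its out-degrees.

\begin{lemma}\label{lemma: digraph}
Let $K\ge1$ and $\delta\in(0,1)$, and let $d$ be sufficiently large. Let $D$ be a digraph with all out-degrees at least $d$ and all in-degrees at most $Kd$. Suppose that $v_0$ has in-degree $0$ and that every vertex is reachable from $v_0$. Then there is a nonempty set $C\subseteq V(D)\setminus\set{v_0}$ such that
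\begin{enumerate}[label=\textup{(C\arabic*)}]
\item\label{C1} at most $\delta d|C|$ arcs leave $C$;
\item\label{C2} for all $x,y\in C$, there is a path in $D$ from $x$ to $y$;
\item\label{C3} for all $x\in C$ and distinct $y,y'\in C$, there are two vertex-disjoint paths in $D$ from $\set{v_0,x}$ to $\set{y,y'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda\defeq100K^2/\delta$, $b\defeq\lceil5\Lambda^2\rceil$ and $N\defeq\lceil100\Lambda^2/\delta^2\rceil$. A \emph{blossom} is a set $B$ with a \emph{base} $r\in B$ such that $v_0\notin B\setminus\set r$ and $N^-(B\setminus\set r)\subseteq B$. It is \emph{large} if $|B|\ge b$, and \emph{small} otherwise. Let $a_B(y)$ be the number of arcs from $B$ to $y$, and define
\[\Phi(B)\defeq\sum_{y\notin B\setminus\set r}\sqrt{a_B(y)}.\]
The set $V(D)$ with base $v_0$ is a large blossom with $\Phi=0$. Fix a smallest large blossom $B$ with $\Phi(B)\le\Lambda d$, and let $r$ be its base. Call the vertices outside $B\setminus\set r$ \emph{exits}. Every path from $v_0$ to a vertex of $B\setminus\set r$ passes through $r$ and afterwards stays in $B\setminus\set r$.

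\smallskip\noindent\emph{Splitting $B$ into blossoms.}
Let $Y$ be a strong component of $D[B\setminus\set r]$ that sends no arc to the rest of $B\setminus\set r$. Then $Y_0\defeq B\setminus Y$ is a blossom with base $r$. For $z\in Y$, let $Y(z)$ be the set of $y\in Y$ such that every path from $v_0$ to $y$ contains $z$.

We check that $Y(z)$ is a blossom with base $z$. Let $w$ be an in-neighbor of a vertex in $Y(z)\setminus\set z$. Then $w\in B$, and every path from $v_0$ to $w$ contains $z$. On such a path $r$ precedes $z$, so $w\ne r$, and the segment from $z$ to $w$ lies in $B\setminus\set r$. Hence $w\in Y$, and so $w\in Y(z)$.

Each $Y(z)$ is the intersection of $Y$ with the subtree rooted at $z$ in the dominator tree of $(D,v_0)$, so these sets are nested or disjoint. Let $Y_1,\dots,Y_m$ be the maximal ones, with bases $z_1,\dots,z_m$. The \emph{parts} $Y_0,\dots,Y_m$ partition $B$, and $m\ge1$. An arc from a part ends in the same part, at some $z_j$, or at an exit.

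\smallskip\noindent\emph{There are many small parts.}
Suppose that $\ell$ parts are large and $n$ are small. Every large part has $\Phi>\Lambda d$ by the choice of $B$. Summing over the large parts and using Cauchy--Schwarz gives
\begin{equation}\label{eq: blossom}
\ell\Lambda d\le\sqrt\ell\,\Lambda d+m\min\big\{Kd,\sqrt{\ell Kd}\big\}.
\end{equation}
If $\ell\ge2$, then $\ell-\sqrt\ell\ge\ell/4$, and so $\ell\Lambda/4\le(\ell+n)K$. Hence in all cases
\begin{equation}\label{eq: few large}
\ell\le1+8Kn/\Lambda.
\end{equation}

Suppose that $n\le N$. Then $\ell$ and $m$ are bounded independently of $d$, and \eqref{eq: blossom} forces $\ell\le1$. If $\ell=0$, then $|B|\le Nb$, so each vertex of $B$ sends at least $d/2$ arcs to exits. Since $a_B(y)\le|B|$, this gives $\Phi(B)\ge\sqrt{|B|}\,d/2>\Lambda d$, a contradiction.

If $\ell=1$, let $Z$ be the large part, and let $w$ be a vertex of a small part. At least $d/2$ out-neighbors $y$ of $w$ are exits. As $\Phi(B)\le\Lambda d$, at least $d/4$ of these have $\sqrt{a_Z(y)}\le4\Lambda$. For each of them,
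\[\sqrt{a_B(y)}-\sqrt{a_Z(y)}\ge\sqrt{a_Z(y)+1}-\sqrt{a_Z(y)}\ge\frac1{10\Lambda}.\]
Therefore $\Phi(B)\ge\Phi(Z)-m\sqrt{Kd}+d/(40\Lambda)>\Lambda d$, again a contradiction. Thus $n>N$.

\smallskip\noindent\emph{The set $C$.}
Let $C$ consist of the bases of the small parts among $Y_1,\dots,Y_m$. Then $|C|\ge N$ and $n\le2|C|$. At most $b|C|$ arcs from $C$ stay in their own part. At most $\sqrt{|C|}\,\Phi(B)\le\delta d|C|/10$ go to exits. By \eqref{eq: few large}, at most $Kd\ell\le\delta d|C|/2$ go to bases of large parts. This proves \ref{C1}. Property \ref{C2} holds because $C\subseteq Y$.

If \ref{C3} fails, then by Menger's theorem one vertex $z$ meets every path from $\set{v_0,x}$ to $\set{y,y'}$. There is a path from $x$ to $y$ inside $Y$, so $z\in Y$. But then $y,y'\in Y(z)$, although they lie in different parts.
\end{proof}

\section{Coloring $K_r$-free graphs}\label{section: coloring}

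In this section we prove Theorem~\ref{theorem: coloring}. By the greedy bound we may assume that $\Delta$ is large. Define
\[s\defeq\lceil600\sqrt\Delta\log\Delta\rceil,\quad k\defeq\Big\lceil\frac{\Delta+\omega}2\Big\rceil+2s,\quad m\defeq\omega+s,\quad T\defeq\Big\lceil\frac ms\log\Delta\Big\rceil+1.\]
Then $m\le2\Delta$ and $T\le2(m/s)\log\Delta\le s$. A proper partial $k$-coloring is \emph{maximum} if it has as few uncolored vertices, or \emph{holes}, as possible. The theorem follows from the next lemma by coloring the holes greedily with $s$ new colors.

\begin{lemma}\label{lemma: few holes}
There is a maximum partial $k$-coloring of $G$ in which every vertex is adjacent to fewer than $s$ holes.
\end{lemma}

Choose a maximum partial coloring $\sigma$ that minimizes $h\defeq\max_vh(v)$, where $h(v)$ is the number of holes adjacent to $v$. Suppose for a contradiction that $h\ge s$.

\subsection{Counting chains}

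The \emph{label} of a colored vertex is its color, and each hole gets a label of its own. Write $u\to x$ if $x$ is colored and is the only neighbor of $u$ with color $\sigma(x)$. A \emph{chain} of length $i$ is a sequence $v_0\to\dots\to v_i$ with distinct labels in which $v_0$ is a hole. To \emph{shift} it, give $v_{j-1}$ the color $\sigma(v_j)$ for $1\le j\le i$, and uncolor $v_i$. The result is a maximum partial coloring. Only the color classes met by the chain change, so chains with disjoint sets of labels can be shifted together.

Let $S_0$ be the set of holes. For $i\ge1$, let $S_i$ be the set of vertices whose in-neighbors in $S_{i-1}$ carry at least $2T$ distinct labels.

\begin{claim}\label{claim: avoid}
Let $x\in S_i$, and let $B$ be a set of at most $2T-i$ labels, not including that of $x$. Then some chain of length $i$ ends at $x$ and has no label in $B$.
\end{claim}

\begin{proof}
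This is trivial for $i=0$. Otherwise, choose $u\in S_{i-1}$ with $u\to x$ whose label is not in $B$, and apply induction to $u$ and $B\cup\set{\sigma(x)}$.
\end{proof}

Let $u\in S_i$ with $i<T$. Every color $c$ other than that of $u$ appears on $N_G(u)$, since otherwise we could shift a chain to $u$ that avoids $c$ and then color $u$ with $c$. Consequently,
\begin{equation}\label{eq: outdeg}
|\set{x:u\to x}|\ge2(k-1)-\Delta\ge m+T.
\end{equation}

For a set $B$ of colors, call a pair of distinct vertices \emph{$B$-free} if both are holes in some maximum partial coloring that has the same color classes as $\sigma$ for the colors in $B$. A set is \emph{$B$-exclusive} if it contains no $B$-free pair and its vertices all have the same color, which is not in $B$. A chain $v_0\to\dots\to v_i$ is \emph{admissible} if $v_j\in S_j$ for all $j<i$.

\begin{claim}\label{claim: count}
Let $i\ge1$ and $|B|+i\le T$, and let $Z$ be $B$-exclusive. At most $2h\omega^{i-1}$ admissible chains of length $i$ end in $Z$ and have no label in $B$.

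Moreover, if $x\notin S_i$, then the number of admissible chains of length $i$ ending at $x$ is at most $2T$ for $i=1$, and at most $2T\cdot2h\omega^{i-2}$ for $2\le i\le T$.
\end{claim}

\begin{proof}
Let $a$ be the color of $Z$, and put $B'\defeq B\cup\set a$. Let $P$ be the set of vertices of $S_{i-1}$ that have an arc into $Z$ and whose label is not in $B$. No vertex of $P$ has color $a$, and each has exactly one arc into $Z$.

No nonadjacent pair $u,u'\in P$ is $B'$-free. To see this, let $u\to z$ and $u'\to z'$ with $z,z'\in Z$. Start from a coloring that witnesses $B'$-freeness, uncolor $z$ and $z'$, and give $u$ and $u'$ the color $a$. The result is proper. If $z=z'$, it contradicts maximality. If $z\ne z'$, it shows that the pair $z,z'$ is $B$-free, which is also impossible.

On the other hand, every pair $u,u'\in P$ with distinct labels is $B'$-free. Indeed, Claim~\ref{claim: avoid} gives a chain of length $i-1$ to $u$ that avoids $B'$ and the label of $u'$. As $|B'|+i\le2T-(i-1)$, it then gives a chain to $u'$ that avoids $B'$ and all labels of the first chain. We shift both.

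It follows that vertices of $P$ with distinct labels are adjacent, so $P$ carries at most $\omega$ labels. If $i=1$, then $P$ is a clique of holes, and $|P|\le h+1\le2h$. If $i\ge2$, then the vertices of $P$ of any one color form a $B'$-exclusive set. A chain that we are counting, with its last vertex removed, ends in one of these sets and avoids $B'$. The first assertion follows by induction. For the second, take $Z=\set x$ and $B=\varnothing$, and note that $P$ now carries fewer than $2T$ labels.
\end{proof}

\subsection{Spreading the holes and proving Lemma~\ref{lemma: few holes}}

Each hole $v_0$ independently generates a random admissible chain as follows. At $v_i$, stop if $i=T$ or $v_i\notin S_i$. Otherwise, move to a uniformly random out-neighbor whose color has not yet appeared on the chain. By \eqref{eq: outdeg} there are at least $m$ choices.

By Claim~\ref{claim: count}, the expected number of these chains that are at a given vertex after $i\ge1$ steps is at most $(2h/m)(\omega/m)^{i-1}$. These bounds sum to at most $2h/s$, and a hole lies only on its own chain. So every vertex lies on at most $2h/s$ chains in expectation. By both parts of the claim and the inequality $(\omega/m)^{T-1}\le1/\Delta$, the expected number of chains \emph{ending} at a given vertex is at most
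\begin{equation}\label{eq: end}
\frac{2T}m\Big(1+\frac{2h}s\Big)+\frac{2h}{m\Delta}\le\frac{12h\log\Delta}{s^2}+\frac{2h}{s\Delta}\le\frac h{100\Delta}.
\end{equation}

Two chains \emph{conflict} if they share a vertex or their shifts give the same color to adjacent vertices. The expected number of chains that give a specified color to a specified vertex is at most $2h/(sm)$. Hence the expected number of chains in conflict with a fixed chain of length at most $T$ is at most
\[(T+1)\frac{2h}s+T\Delta\frac{2h}{sm}\le\frac{20h\Delta\log\Delta}{s^2}\eqqcolon K.\]

Activate each hole independently with probability $\eta\defeq1/(128K)$. Put $\mu\defeq\eta h$ and $r\defeq\lceil\mu/4\rceil$, and note that $\mu\ge128\log\Delta$. We apply Lemma~\ref{lemma: LLL} with $\lambda\defeq\eta/16$ and one variable per hole, recording its chain and whether it is active. There are three kinds of bad events. For each we bound the total cost at one variable.
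\begin{enumerate}[itemsep=3pt]
\item \emph{Two given holes are active and their chains conflict.} The total cost is at most $\eta^2Ke^{2\lambda}\le\lambda/4$.
\item \emph{A given vertex $v$ with $h(v)\ge h/2$ is adjacent to fewer than $r$ active holes.} By the Chernoff bound, this event has cost at most $e^{-\eta h(v)/16}\le e^{-\mu/32}$. The total cost is at most $\Delta^{-3}$.
\item \emph{For a given vertex $v$ and $r$ given holes, all these holes are active and their chains end in $N_G(v)$.} A chain ends in at most $\Delta$ neighborhoods. By \eqref{eq: end} and $r-1\ge\mu/5$, the total cost is at most
\[\Delta\,\frac{(\mu/100)^{r-1}}{(r-1)!}\,e^{\lambda r}\le\Delta\Big(\frac e{10}\Big)^{r-1}\le\Delta^{-3}.\]
\end{enumerate}
Since $\eta\ge\mu/\Delta$, these costs sum to at most $\lambda/2$. So there is an outcome with no bad event.

Shift the chains of all active holes. As no two of them conflict, we obtain a maximum partial coloring. Every neighborhood gains at most $r-1<h/2$ holes, and every neighborhood that had at least $h/2$ holes loses at least $r$. This contradicts the minimality of $h$, and proves Lemma~\ref{lemma: few holes} and Theorem~\ref{theorem: coloring}. \qed

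\section{Correspondence coloring $K_r$-free graphs}\label{section: DP}

In this section we prove Theorem~\ref{theorem: DP}. Write $\omega\defeq\omega(H)$. After rescaling $\eps$ and shrinking the lists, we may assume that $\eps\le1/20$ and
\[\frac{\deg_G(v)+\omega}2+10\eps\Delta\le|L(v)|\le2\Delta\qquad\text{for all }v.\]
Put $\theta\defeq\eps^6$ and $\xi\defeq\eps^2\theta^4/2$. From now on, implicit constants may depend on $\eps$, and $\Delta$ is sufficiently large. We will repeatedly use that the colors in one list have pairwise disjoint neighborhoods in $H$.

\subsection{Choosing a coloring with one hole}

Let $M$ be given by Lemma~\ref{lemma: near cliques} for $H$, $\eps$, $\xi$ and $K\defeq2\theta^{-2}$. The following notions depend only on the cover and $M$.
\begin{itemize}[itemsep=3pt]
\item Distinct vertices $u,u'$ of $G$ are \emph{partners} if at least $\eps\theta^2\Delta$ edges of $M$ join $L(u)$ to $L(u')$. At most $2\xi\Delta^2$ edges of $M$ meet a list, so each vertex has at most $\eps\theta^2\Delta$ partners.
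\item Colors $\beta,\beta'$ are \emph{close} if $e_H(N_H(\beta),N_H(\beta'))\ge\theta^2\Delta^2$. A color is close to at most $\theta^{-2}$ colors of any one list.
\item Let $J$ be the graph on $V(H)$ that joins two colors if they are close and their owners are partners. Put $H^+\defeq H\cup J$. In $H^+$, each color has degree at most $2\Delta$, has $O(1)$ neighbors in any one list, and has none in its own list.
\item A color $\beta\in L(u)$ is \emph{safe} if at most $\eps\Delta$ colors of $L(u)$ have an $M$-neighbor $\alpha'$ with $|N_H(\alpha')\cap N_H(\beta)|\ge\theta\Delta$. Each $\alpha'$ satisfies this inequality for at most $\theta^{-1}$ colors $\beta\in L(u)$. So a list has at most $2\xi\Delta/(\eps\theta)\le\eps\Delta$ unsafe colors.
\end{itemize}

We will find a coloring that uses only safe colors; call such a coloring \emph{safe}. Suppose there is none. Keeping the notions above fixed, delete vertices of $G$ and their lists until $G$ is a minimal graph without a safe coloring. Fix $v_0\in V(G)$. Among the safe colorings $I$ of $G-v_0$, choose one that spans the fewest edges of $J$. Write $\sigma(x)$ for the color of $x\ne v_0$ in $I$.

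A safe color $\alpha\in L(u)$ is a \emph{door from $u$ to $x$} if $N_H(\alpha)\cap I=\set{\sigma(x)}$. We call $x$ its \emph{target}, and $u$ and $x$ its \emph{ends}. Let $Q_x$ be the set of doors to $x$, with $Q_{v_0}\defeq\varnothing$. These sets are pairwise disjoint, and the doors in $Q_x$ are owned by distinct neighbors of $x$. We use doors as follows:
\begin{enumerate}[label=($\ast$)]
\item\label{recolor} Give each vertex of a set $Z$ a door from it to a vertex of $Z$, so that these doors are pairwise nonadjacent in $H$, and keep all other colors. The result is a safe coloring of $G$ if $v_0\in Z$, and of $G-v_0$ otherwise.
\end{enumerate}

Say that a color $\alpha$ \emph{shadows} $x$ if $|N_H(\alpha)\cap Q_x|\ge\theta\Delta$. For $u\ne u'$, write $u\approx u'$ if $e_H(Q_u,Q_{u'})\ge\theta^2\Delta^2$. A color shadows at most $\theta^{-1}$ vertices, and each $u$ has $u\approx u'$ for at most $\theta^{-2}$ vertices $u'$. If $u\approx u'$, then $\sigma(u)$ and $\sigma(u')$ are close. Otherwise, fewer than $\theta\Delta$ doors to $u$ shadow $u'$.

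A door $\alpha$ from $u$ to $x$ is \emph{good} if
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} $x$ is not a partner of $u$;
\item\label{G2} $\alpha$ has no $J$-neighbor in $I$;
\item\label{G3} no $M$-neighbor of $\alpha$ shadows $u$;
\item\label{G4} whenever $\alpha$ has an $M$-neighbor in $L(u')$ with $u'\approx u$, the vertices $u,u'$ are partners.
\end{enumerate}
Each condition fails for at most $\eps\Delta$ doors from $u$. For \ref{G1}, \ref{G2} and \ref{G4} this follows from the counts above. For \ref{G3} it holds because $Q_u\subseteq N_H(\sigma(u))$ and $\sigma(u)$ is safe, or because $u=v_0$. By \ref{G1} and the definition of a cover,
\begin{equation}\label{eq: consecutive}
\text{a good door to $x$ is not adjacent in $H^+$ to any door from $x$.}
\end{equation}

Let $D$ be the digraph on $V(G)$ whose arcs are the good doors. Call $u$ \emph{free} if at least $\eps\Delta$ of its safe colors have no $H$-neighbor in $I$. At most $\deg_G(u)$ edges of $H$ join $L(u)$ to $I$. So a vertex $u$ that is not free owns at least $2(|L(u)|-2\eps\Delta)-\deg_G(u)\ge\omega+16\eps\Delta$ doors. Hence
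\begin{equation}\label{eq: good doors}
|N^+(u)|\ge\omega+12\eps\Delta\qquad\text{if $u$ is not free.}
\end{equation}

\subsection{A sparse set without conflicts}

Put $d\defeq\log^2\Delta$ and $p\defeq d/\Delta$. The \emph{test sets} are the following subsets of $V(G)$, each of size at most $\Delta$:
\begin{itemize}
\item for each vertex $u$, the sets $N_G(u)$ and $N^+(u)$, and the set of partners of $u$;
\item for each color $\alpha$ and vertex $u$, the set of owners of the doors in $N_H(\alpha)\cap Q_u$;
\item for all vertices $u,u'$, the set of owners of the doors to $u$ that shadow $u'$.
\end{itemize}
For $F,X\subseteq V(G)$, put $U(F,X)\defeq N^+(F)\cap N^-(X)$.

Given $A\subseteq V(G)$, a good door is \emph{internal} if both of its ends are in $A$. A good door is \emph{clean} if it is not adjacent in $H^+$ to any internal door with a different target.

\begin{proposition}\label{prop: sample}
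There is a set $A\subseteq V(G)$ containing $v_0$ such that
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item\label{A1} $\big||S\cap A|-p|S|\big|\le\theta d$ for every test set $S$;
\item\label{A2} $|U(F,X)\cap A|\le p|U(F,X)|+\theta d|F\cup X|$ for all $F,X\subseteq V(G)$;
\item\label{A3} every internal door is clean;
\item\label{A4} for each $x\in A$, at most $\eps\Delta$ good doors to $x$ are not clean.
\end{enumerate}
\end{proposition}

\subsection{Proof of Theorem~\ref{theorem: DP} assuming Proposition~\ref{prop: sample}}

Fix such a set $A$. By \ref{A1}, each vertex has at most $2d$ neighbors and at most $2d$ partners in $A$.

No free vertex $u$ is reachable from $v_0$ in $D[A]$. Otherwise, give every vertex before $u$ on a path from $v_0$ to $u$ its door along the path. These doors are pairwise nonadjacent by \ref{A3}, and at most $2d$ colors of $L(u)$ are adjacent to them in $H$. So $u$ has a safe color adjacent neither to these doors nor to $I$, and we obtain a safe coloring of $G$.

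By \eqref{eq: good doors} and \ref{A1}, the part of $D[A]$ reachable from $v_0$ therefore has out-degrees at least $p\omega+11\eps d$ and in-degrees at most $2d$. Apply Lemma~\ref{lemma: digraph} to it, with $\eps d$, $2/\eps$ and $\eps$ in place of $d$, $K$ and $\delta$. We obtain a set $C\subseteq A$ that satisfies \ref{C2} and \ref{C3} in $D[A]$, and is left by at most $\eps^2d|C|$ arcs of $D[A]$. Define
\[\widehat C\defeq\set{u\in V(G):|N^-(u)\cap C|\ge\eps^4d}.\]

\begin{claim}\label{claim: overfull}
There are $x\in C$ and a set $Q$ of at least $\omega+2\eps\Delta$ clean doors to $x$ with the following property. If $u$ owns a door in $Q$, then $u\in\widehat C\setminus A$, and all good doors from $C$ to $u$ are clean.
\end{claim}

\begin{proof}
Let $C'$ be the set of vertices of $C$ with at least $\eps^2d$ in-neighbors in $C$. Counting the arcs inside $C$ gives $2d|C'|+\eps^2d|C|\ge(11\eps-\eps^2)d|C|$, so $|C'|\ge5\eps|C|$. Hence the number of arcs inside $C'$ is at least
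\[(p\omega+11\eps d)|C'|-2\eps^2d|C|\ge(p\omega+10\eps d)|C'|.\]

We use \ref{A2} to transfer this count from $A$ to the whole digraph. Put each vertex of $C$ into $F$ with probability $1/(\eps^3d)$, and each vertex of $C'$ into $X$ with probability $q\defeq\eps/d$, all independently. Write $U\defeq U(F,X)$.

A vertex $u\in C'$ lies in $N^+(F)$ with probability at least $1-e^{-1/\eps}\ge1-\eps$. If it has $a\le2d$ out-neighbors in $C'$, then it lies in $N^-(X)$ with probability at least $qa-(qa)^2/2\ge(1-\eps)qa$. Since $p\omega+10\eps d\le2d$, we get
\[\E|U\cap A|\ge(1-\eps)^2q(p\omega+10\eps d)|C'|\ge q(p\omega+6\eps d)|C'|.\]
A vertex outside $\widehat C$ lies in $N^+(F)$ with probability at most $\eps$. So, if $\Sigma$ is the number of arcs from $\widehat C$ to $C'$, then
\[p\,\E|U|\le q(p\Sigma+\eps d|C'|),\qquad\theta d\,\E|F\cup X|\le2\eps^3|C|\le q\eps d|C'|.\]
Taking expectations in \ref{A2} yields $\Sigma\ge(\omega+4\eps\Delta)|C'|$.

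Call $u$ \emph{spoiled} if $u\in A$ or some good door from $C$ to $u$ is not clean. The neighbors and partners of a vertex $y$ own $O(d^2)$ internal doors, each of which has $O(1)$ $H^+$-neighbors in $L(y)$. So $y$ owns $O(d^2)$ good doors that are not clean, and there are $O(d^2|C|)$ spoiled vertices outside $A$. It follows that $O(d^3|C|)=o(\Delta|C'|)$ arcs go from spoiled vertices to $C'$. Thus some $x\in C'$ has at least $\omega+3\eps\Delta$ unspoiled in-neighbors in $\widehat C$. By \ref{A4}, at least $\omega+2\eps\Delta$ of the corresponding doors are clean.
\end{proof}

Fix $x$ and $Q$ as in Claim~\ref{claim: overfull}.

\begin{claim}\label{claim: no J}
If $u$ owns a door $\alpha\in Q$, then $\sigma(u)$ has no $J$-neighbor in $I$.
\end{claim}

\begin{proof}
Take a good door $\beta$ from some $y\in C$ to $u$. By \ref{C2} there is a path from $x$ to $y$ in $D[A]$, and together with $\beta$ and $\alpha$ it forms a cycle. The doors on this cycle are clean and have distinct targets, and $\alpha\beta\notin E(H^+)$ by \eqref{eq: consecutive}. So they are pairwise nonadjacent in $H^+$. Recolor the cycle by \ref{recolor}. By \ref{G2}, the new coloring of $G-v_0$ spans no new edge of $J$, and it no longer contains $\sigma(u)$. The claim follows from the choice of $I$.
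\end{proof}

\begin{claim}\label{claim: augment}
Let $\alpha,\alpha'\in Q$ be distinct and nonadjacent in $H$, with owners $u,u'$. Then $\alpha$ shadows $u'$, or $\alpha'$ shadows $u$, or $u\approx u'$.
\end{claim}

\begin{proof}
Suppose not. Each of $u,u'$ receives at least $\eps^4d>4\theta d+1$ good doors from $C$. By \ref{A1}, at most $2\theta d$ doors from $A$ to $u$ are $H$-adjacent to $\alpha'$, and at most $2\theta d$ of them shadow $u'$. Choose a good door $\beta$ from some $y\in C$ to $u$ that does neither. Now neither $\alpha$ nor $\beta$ shadows $u'$. So, in the same way, there is a good door $\beta'$ from some $y'\in C\setminus\set y$ to $u'$ that is $H$-adjacent to neither $\alpha$ nor $\beta$. Together with \eqref{eq: consecutive}, this shows that $\alpha,\alpha',\beta,\beta'$ are pairwise nonadjacent in $H$.

By \ref{C3} there are two vertex-disjoint paths in $D[A]$ from $\set{v_0,x}$ to $\set{y,y'}$. The doors on these paths are internal. Their targets are distinct, and differ from $x$, $u$ and $u'$. These doors and $\alpha,\alpha',\beta,\beta'$ are all clean, so they are pairwise nonadjacent in $H$. Applying \ref{recolor} to the vertices of the two paths together with $u$ and $u'$ gives a safe coloring of $G$, a contradiction.
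\end{proof}

By Claim~\ref{claim: augment}, the set $Q$ spans at most $(\theta^{-1}+\theta^{-2})|Q|\le K|Q|$ non-edges of $H$. As $|Q|>\omega+\eps\Delta$, one of these non-edges $\alpha\alpha'$ is an edge of $M$. Let $u,u'$ be the owners. By \ref{G3}, $\alpha'$ does not shadow $u$ and $\alpha$ does not shadow $u'$. So $u\approx u'$ by Claim~\ref{claim: augment}. Then $\sigma(u)$ and $\sigma(u')$ are close, and $u,u'$ are partners by \ref{G4}. Hence $\sigma(u)\sigma(u')\in E(J)$, contrary to Claim~\ref{claim: no J}. This proves Theorem~\ref{theorem: DP}. \qed

\section{Proof of Proposition~\ref{prop: sample}}\label{section: sample}

Put $v_0$ into $A$, and include every other vertex independently with probability $p$. We apply Lemma~\ref{lemma: LLL} with $\lambda\defeq\theta^2p/24$ and one variable for each vertex other than $v_0$. We ignore events of probability zero. It suffices to show that each of the five families below has total cost $o(p)$ at a given vertex $w\ne v_0$.

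\subsection{Establishing \ref{A1} and \ref{A2}}

The first family consists of the events that \ref{A1} fails for a given test set. Such an event involves at most $\Delta$ variables. The vertex $v_0$ changes the count by at most one, so the event has probability at most $2e^{-\theta^2d/12}$ by the Chernoff bound. Its cost is thus at most $2e^{-\theta^2d/24}$. The vertex $w$ owns at most $\Delta$ doors, and so lies in $O(\Delta^2)$ test sets. Since $d=\log^2\Delta$, the total cost is $o(p)$.

Let $G^2$ be the graph joining vertices at distance at most two in $G$. If $Z_1,Z_2,\dots$ are the components of $G^2[F\cup X]$, then $U(F,X)$ is the disjoint union of the sets $U(F\cap Z_i,X\cap Z_i)$. So it is enough to prove \ref{A2} when $F\cup X$ is connected in $G^2$. The second family consists of the events that it fails for such a pair.

If $|F\cup X|=z$, then $|U(F,X)|\le\Delta z$, and the same estimate shows that the event has cost at most $2e^{-\theta^2dz/24}$. If it involves $w$, then $F\cup X$ contains a neighbor of $w$. The total cost is therefore at most
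\[\sum_{z\ge1}\Delta(3e\Delta^2)^z\cdot2e^{-\theta^2dz/24}=o(p).\]

\subsection{Establishing \ref{A3} and \ref{A4}}

Recall that each vertex is an end of at most $2\Delta$ doors, and that $v_0$ is never a target.

The third family has an event for each pair of good doors that are adjacent in $H^+$ and have different targets, namely that both are internal. By \eqref{eq: consecutive}, the two doors have four distinct ends. The vertex $w$ is an end in $O(\Delta^2)$ such pairs. Only $O(\Delta)$ of these also involve $v_0$, because there is at most one door from $v_0$ to $w$, and each door at $w$ has $O(1)$ $H^+$-neighbors in $L(v_0)$. The total cost is $O(\Delta^2p^4+\Delta p^3)=o(p)$. Avoiding these events gives \ref{A3}.

Let $Q_x^*$ be the set of good doors to $x$. Call a good door $\gamma$ \emph{heavy for $x$} if its target is not $x$ and it has more than $\sqrt\Delta$ $H^+$-neighbors in $Q_x^*$. By \eqref{eq: consecutive}, $x$ is not the owner of $\gamma$ either. The fourth family has an event for each such pair $(\gamma,x)$, namely that $\gamma$ is internal and $x\in A$. A door is heavy for $O(\sqrt\Delta)$ vertices. For a given vertex there are $O(\Delta^{3/2})$ heavy doors, of which $O(\sqrt\Delta)$ are owned by $v_0$. So $w$ is involved in $O(\Delta^{3/2})$ of these events, and $O(\sqrt\Delta)$ of them also involve $v_0$. The total cost is $O(\Delta^{3/2}p^3+\sqrt\Delta\,p^2)=o(p)$.

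Finally, let $\mathcal D_x$ be the set of good doors with an $H^+$-neighbor in $Q_x^*$. Then $|\mathcal D_x|\le2\Delta^2$, and each door lies in at most $2\Delta$ of these sets. Put $r\defeq\lceil\Delta^{1/4}\rceil$. The fifth family has an event for each $x$ and each set of $r$ doors in $\mathcal D_x$ with pairwise disjoint ends, namely that all of them are internal. The total cost is at most
\[4\Delta^2\binom{2\Delta^2}{r-1}p^{2r-1}e^{2r\lambda}\le8\Delta^2\Big(\frac{2ed^2}{r-1}\Big)^{r-1}=o(p).\]

By Lemma~\ref{lemma: LLL}, some outcome avoids all five families. It remains to check \ref{A4}. Let $x\in A$. By \ref{A1}, each vertex is an end of at most $4d$ internal doors. A maximal set of internal doors in $\mathcal D_x$ with pairwise disjoint ends has fewer than $r$ members, so $\mathcal D_x$ contains at most $8dr$ internal doors. None of them is heavy for $x$. Hence at most $8dr\sqrt\Delta\le\eps\Delta$ good doors to $x$ are not clean. \qed

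\section{Concluding Remarks}\label{section: remarks}

Conjecture~\ref{conj: Reed} remains open, even for large $\Delta$. The error in Theorem~\ref{theorem: coloring} reflects a balance in the proof. With $s$ spare colors, a hole needs about $\Delta/s$ steps to spread out, and each step rules out one color for the rest of its chain. This limits the argument of \S\ref{section: coloring} to $s\ge\sqrt\Delta$. The recolorings in \S\ref{section: DP} have no restriction on their length, but the sparsification behind them loses more than $\sqrt\Delta$ colors.

Because of the Regularity Lemma, the error term in Theorem~\ref{theorem: DP} is very weak. It would be interesting to replace it by $O(\Delta^{1-c})$ for some $c>0$.

We use the degrees in $G$, rather than those in $H$, to bound the number of edges between a list and a partial coloring. Color-degree versions of coloring theorems are discussed in \cite[\S7]{DJM}, and we expect that one holds here as well.

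\begin{conjecture}
Let $(L,H)$ be a correspondence cover of a graph $G$, where $H$ has maximum degree at most $\Delta$. If every list has size at least $(\Delta+\omega(H))/2+o(\Delta)$, then $G$ has an $(L,H)$-coloring.
\end{conjecture}

\end{document}
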